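\documentclass[reqno]{amsart}
\usepackage[a4paper,hmargin=2cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\atanh}{atanh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ent}{Ent}

\title[Pairing of TAP solutions]{On the pairing of TAP solutions in the Sherrington-Kirkpatrick model}
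\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To reconcile the Bray-Moore count of TAP solutions with Morse theory, Aspelmeier, Bray and Moore argued that the solutions come in nearly degenerate pairs. We prove this for the annealed count, at zero field and at every temperature below the critical one. All but a vanishing fraction of the solutions form pairs made of a local maximum and a saddle of index one, at Euclidean distance of order one. The free energy barrier within a pair is of order $N^{-1/2}$, rather than $N^{-2}$ as had been predicted, and we find its limit law. We also show that the solutions which dominate the count satisfy Plefka's condition strictly.
\end{abstract}

\maketitle

\section{Introduction}

The Kac-Rice formula gives access to the number of critical points of many high-dimensional random functions \cite{ABC,BBM}. One of its earliest uses in spin glass theory is the count, by Bray and Moore \cite{BM}, of the solutions of the Thouless-Anderson-Palmer (TAP) equations \cite{TAP} for the Sherrington-Kirkpatrick model. Whether the objects so counted are metastable states, and how their number can agree with Morse theory, was disputed for decades. In this paper we determine the geometry of the landscape around them.

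Let $G$ be an $N\times N$ GOE matrix with $\E[G_{ij}^2]=(1+\delta_{ij})/N$. At zero field the TAP free energy is
\begin{equation}\label{eq:F}
F(m):=\frac\beta2(m,Gm)+\Ent(m)+\frac{N\beta^2}{4}(1-Q(m))^2,\qquad Q(m):=\frac{\|m\|^2}{N},\qquad m\in(-1,1)^N,
\end{equation}
where $\Ent(m)$ is the entropy of independent $\pm1$ spins with means $m_i$. In this normalisation the critical point is $\beta=1$, and states are local maxima of $F$. Let $\Crit=\Crit(G)$ be the set of nonzero critical points and $\cN$ its cardinality. Write $\lambda_1\geq\lambda_2\geq\cdots$ for the eigenvalues of $\nabla^2F(m)$. The \emph{index} of $m$ is the number of positive eigenvalues, and $\cN_k$ counts the points of index $k$.

Bray and Moore predicted that for $\beta>1$ the exponential growth rate of $\E\cN$ is a stationary value of
\begin{equation}\label{eq:BM}
\Sigma_{\rm BM}(q,\Delta,\lambda):=-\lambda q-\Delta(1-q)-\frac{\Delta^2}{2\beta^2}+\log\int_\R\exp\Big(\lambda\tanh^2x-\frac{(x-\Delta\tanh x)^2}{2\beta^2q}\Big)\frac{dx}{\sqrt{2\pi\beta^2q}}.
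\end{equation}
They removed the absolute value from the Kac-Rice determinant, as if every solution were a local maximum. They also selected one of two possible saddle points for that determinant, a choice which is correct under Plefka's condition $\beta^2N^{-1}\sum_i(1-m_i^2)^2\leq1$ \cite{Ple}. Kurchan \cite{Kur} objected that without the absolute value one computes an Euler characteristic, which cannot be exponentially large. This led to competing formulas, see \cite{CGPM,CLPR}.

Aspelmeier, Bray and Moore \cite{ABM} proposed the following way out. At a typical solution the Hessian has one isolated eigenvalue which vanishes as $N\to\infty$. Solutions of index zero and one occur in close pairs, which cancel in the Euler characteristic, and higher indices are exponentially rarer. This picture was supported by a supersymmetry argument \cite{PR} and by simulations \cite{CGP,ABBM}, and was developed further in \cite{MLC}. Aspelmeier and Moore \cite{AM} later predicted that the barrier within a pair is of order $N^{-2}$.

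We prove this picture, and correct the size of the barrier, for the measure under which the Bray-Moore computation is carried out. This is the law $\Q_N$ of the pair $(m,G)$ given by
\begin{equation}\label{eq:Q}
\Q_N[\varphi]:=\frac{1}{\E\cN}\,\E\sum_{m\in\Crit(G)}\varphi(m,G).
\end{equation}
The constants in the result are explicit averages over the coordinates of $m$. Put $x_i:=\atanh m_i$, $a_i:=1-m_i^2$, and let $\av\cdot$ denote the average over $i$. Define
\begin{equation}\label{eq:par}
\begin{gathered}
q:=\av{m^2},\qquad t:=\beta^2q,\qquad u:=\beta^2(1-q),\qquad
\Delta:=\frac12\Big(\frac{\av{mx}}{q}-u\Big),\qquad \Lambda:=\Delta\frac{\av{m(m-ax)}}{\av{am^2}},\\
\eta:=\Delta x+\Lambda m,\qquad \Gamma:=\av{ma\eta^3}-3tq\Delta^3,\qquad W:=q(\Delta^2+\Lambda).
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:main}
Let $\beta>1$. There are a constant $c=c(\beta)>0$ and a partial matching of $\Crit(G)$ such that the following holds with $\Q_N$-probability tending to one. The solution $m$ is matched to a solution $m'$, one of the two is a nondegenerate local maximum and the other has index one, and $t,\Gamma,W\in[c,1/c]$. Moreover, under $\Q_N$,
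\begin{equation}\label{eq:main}
\left(\sqrt{\frac{\Gamma}{4tW}}\,\|m-m'\|,\ \ W\sqrt{\frac{N}{4t\Gamma}}\,|\lambda_1|,\ \ \frac34\sqrt{\frac{N\Gamma}{t^3}}\,|F(m)-F(m')|\right)\ \longrightarrow\ \big(\sE^{1/2},\sE^{1/2},\sE^{3/2}\big)
\end{equation}
in distribution, where $\sE$ is a standard exponential random variable. In particular $\E\cN_0/\E\cN\to\frac12$ and $\E\cN_1/\E\cN\to\frac12$.
\end{theorem}

Note that $F$ and $\|m\|^2$ are of order $N$, so the two members of a pair are extremely close. The proof gives a path which leaves the local maximum, descends to the saddle, and then rises above its initial height. Thus the local maxima that dominate the Bray-Moore count can be escaped at a total free energy cost of order $N^{-1/2}$.

On the way to Theorem \ref{thm:main} we obtain the following statement at exponential scale.

\begin{theorem}\label{thm:exp}
Let $\beta>1$. Then $N^{-1}\log\E\cN\to\Sigma(\beta)>0$, where $\Sigma(\beta)$ is the largest value of \eqref{eq:BM} at a stationary point with $\Delta>0$. There is $c>0$ with the following property. For every $\e>0$ there is $c'>0$ such that, for $N$ large,
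\begin{equation}\label{eq:exp}
\Q_N\big(\beta^2\av{a^2}\leq1-c,\ \ \lambda_2\leq-c,\ \ |\lambda_1|\leq\e\big)\geq1-e^{-c'N}.
\end{equation}
\end{theorem}

Plefka's condition is not imposed in the definition of $\cN$: it is a conclusion, and it justifies the saddle point chosen in \cite{BM}. Both theorems are annealed, and we do not prove that $N^{-1}\log\cN$ is close to $\Sigma(\beta)$ for a typical $G$. By Markov's inequality, however, with high probability at most $e^{N(\Sigma(\beta)-c'/2)}$ solutions violate the event in \eqref{eq:exp}. So wherever the typical count has the annealed exponent, as predicted in \cite{BM}, that event describes almost all solutions of a typical sample.

The closest rigorous works are \cite{FMM} and \cite{BCG}. Fan, Mei and Montanari \cite{FMM} obtained a Kac-Rice upper bound for the number of TAP solutions with $Q(m)$ bounded away from zero. Belius, Concetti and Genovese \cite{BCG} computed the conditional determinant at exponential scale, including a prefactor due to an outlier, as a step towards the annealed complexity. Their work is our starting point. Neither paper identifies the dominant solutions, their index or their neighbours. Boursier \cite{Bou1,Bou2} and Pei \cite{Pei} study the complexity and the existence of states of the generalized TAP functional, which is a different function. For the quenched complexity in the physics literature see \cite{MLC,DL}. In the pure spherical model TAP solutions also occur in couples of consecutive index \cite{ABC}, but these are at macroscopic distance.

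The proof has two main ingredients. The first is a set of integration by parts identities at the maximisers of the annealed variational problem. They yield Plefka's condition, the vanishing of the outlier, and the non-vanishing of the cubic term along its eigenvector. The second is a way to get \eqref{eq:main} without a central limit theorem. Every typical solution lies near a fold of the family $G+rN^{-1}I$, $r\in\R$. For fixed $r$ this shift is an absolutely continuous change of the disorder, and it multiplies the expected number of solutions by an explicit exponential factor. Hence the distance from the fold, measured in $r$, is exponentially distributed. That marginal solutions are created and destroyed by very small perturbations was argued heuristically in \cite{MLC}.

The paper is organised as follows. Section \ref{sec:KR} sets up the Kac-Rice formula and the estimates on the bulk of the Hessian. Section \ref{sec:var} analyses the variational problem. In Section \ref{sec:soft} we study the soft mode and the determinant at a typical solution. Theorem \ref{thm:exp} is proved in Section \ref{sec:exp} and Theorem \ref{thm:main} in Section \ref{sec:pairs}.

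\subsection{Notation}
We fix $\beta>1$. Constants $c,C>0$ depend only on $\beta$ and on parameters that are being held fixed. Functions of vectors act coordinatewise, $\|\cdot\|$ is the Euclidean or the operator norm, and $A:=\diag(a_i)$. If $\mu$ is a law for $x\in\R$, we put $m=\tanh x$, $a=1-m^2$, write $\av\cdot$ for the expectation, and use \eqref{eq:par} in the same way. Throughout,
\[
\omega:=x-\Delta m,\qquad\text{so that}\qquad\av{m\omega}=q(\Delta+u).
\]
An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$. Lipschitz constants of functions of a GOE matrix $G'$ refer to the Frobenius norm of $\sqrt N\,G'$. A function that is Lipschitz on a subset is extended with the same constant before Gaussian concentration is applied.

\section{Preliminaries on the Kac-Rice formula}\label{sec:KR}

With $y:=x+um$ we have
\[
\nabla F(m)=\beta Gm-y,\qquad\nabla^2F(m)=\beta G-A^{-1}-uI+\frac{2\beta^2}{N}mm^T.
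\]
Let $P$ be the orthogonal projection on $m^\perp$. The vector $\beta Gm$ is centred Gaussian with covariance $t(2I-P)$. Conditionally on $\nabla F(m)=0$, the matrix $G$ is distributed as
\begin{equation}\label{eq:cond}
G_m:=PG'P+\frac{my^T+ym^T}{\beta\|m\|^2}-\frac{(m,y)\,mm^T}{\beta\|m\|^4},
\end{equation}
where $G'$ is a GOE matrix. Put $H:=-A^{1/2}\nabla^2F(m)A^{1/2}$. Almost surely all nonzero critical points are nondegenerate, and the Kac-Rice formula \cite[Chapter 6]{AW}, written in the variable $x$, reads
\begin{equation}\label{eq:KR}
\E\sum_{m\in\Crit}\varphi(m,G)=\int_{\R^N}\rho(x)\,\E\big[|\det H|\,\varphi(m,G_m)\big]dx,\qquad
\rho(x):=\frac{\exp\big(-\frac{N\av{\omega^2}}{2t}-\frac{N(\Delta+u)^2}{2\beta^2}\big)}{\sqrt2\,(2\pi t)^{N/2}},
\end{equation}
for $\varphi\geq0$. On the right, $H$ is evaluated at $G=G_m$. We used the identity $\av{y^2}-\av{my}^2/(2q)=\av{\omega^2}+q(\Delta+u)^2$. We compare $H$ with
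\[
M:=I+uA-\beta A^{1/2}G'A^{1/2},\qquad\text{and put}\qquad R:=A^{1/2}M^{-1}A^{1/2},\qquad n:=\frac{A^{1/2}m}{\|A^{1/2}m\|}.
\]
The difference $H-M$ has rank at most two, and $H$ and $M$ have the same compression to $n^\perp$, which we call $H_\perp$. Let
\begin{equation}\label{eq:Ups}
\Upsilon:=\min_{B\geq0}\Big\{\av{\log(1+Ba)}+\frac{(u-B)^2}{2\beta^2}\Big\}.
\end{equation}
The derivative of the expression in braces is $B(\beta^{-2}-\av{a^2/(1+Ba)})$. So the minimiser is unique. It is $B=0$ if $\beta^2\av{a^2}\leq1$, and otherwise it solves $\beta^2\av{a^2/(1+Ba)}=1$. In both cases $\beta^2\av{a/(1+Ba)}=u-B$.

The next lemma is a version of the determinant estimates of \cite{FMM,BCG} that is uniform in $m$. For a related use of the Sudakov-Fernique inequality see \cite{CFM}.

\begin{lemma}\label{lem:bulk}
The following estimates are uniform in $m\neq0$.
\begin{enumerate}
\item[(i)] For every $k\geq1$, $\E|\det H|^k\leq(1+\|x\|_\infty)^{2k}e^{kN\Upsilon+o(N)}$.
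\item[(ii)] If $\beta^2\av{a^2}\leq1-c$, there is $c_0>0$ such that the convex set $\Omega_0:=\{G':M\geq c_0,\ \|G'\|\leq3\}$ has probability at least $1-e^{-c_0N}$ for $N$ large. Moreover, w.o.p.,
\[
N^{-1}\log\det M=\Upsilon+o(1),\qquad N^{-1}\Tr R=1-q+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\e,\delta\geq0$ be small, put $b:=a/(1-\e-\delta a)$, and suppose that $\beta^2\av b\leq u+\delta$. Let $g$ be a standard Gaussian vector. The increments of the process $(\xi,G'\xi)$ are dominated by those of $2\|\xi\|(g,\xi)/\sqrt N$. For $\xi=A^{1/2}z$ with $\|z\|=1$, the Cauchy-Schwarz inequality gives
\[
\frac{2\beta\|\xi\|(g,\xi)}{\sqrt N}-u\|\xi\|^2\leq(\beta^2\av{g^2b}-u)\|\xi\|^2+\sum_i\frac{\xi_i^2}{b_i}\leq1-\e+\beta^2|\av{g^2b}-\av b|.
\]
By the Sudakov-Fernique inequality and concentration, $M\geq\e-\e'$ with exponentially high probability, for any fixed $\e'>0$. The choice $\e=\delta=0$ is always allowed. Under the hypothesis of (ii) we may take $0<\e\ll\delta\ll1$, since $\beta^2\av b=u+\delta\beta^2\av{a^2}+O(\e+\delta^2)$. This proves the claim on $\Omega_0$.

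Now fix $\e>0$ and assume first that $\min_ia_i\geq\delta>0$. With $D:=(1+\e)A^{-1}+uI$ we have $M+\e=A^{1/2}(D-\beta G')A^{1/2}$, which w.o.p. is at least $\e/2$. By Pastur's theorem \cite{Pas} and concentration, for $z\geq0$ the quantity $N^{-1}\Tr(D+z-\beta G')^{-1}$ equals, up to $o(1)$, the smallest solution $\chi(z)$ of $\chi=\av{(D+z-\beta^2\chi)^{-1}}$. Integrating in $z$, we find that $N^{-1}\log\det(D-\beta G')$ is, up to $o(1)$, the value at $\chi(0)$ of
\[
\chi\mapsto\av{\log(D-\beta^2\chi)}+\beta^2\chi^2/2.
\]
The derivative of this function is concave, and it is positive at $\chi=1-q$. So $\chi(0)$ is its minimiser on $(-\infty,1-q]$. Substituting $B=u-\beta^2\chi$ we obtain, w.o.p.,
\begin{equation}\label{eq:logdet}
N^{-1}\log\det(M+\e)=\min_{B\geq0}\Big\{\av{\log(1+\e+Ba)}+\frac{(u-B)^2}{2\beta^2}\Big\}+o(1).
\end{equation}
Replacing $a$ by $\max(a,\delta)$ changes $M$ by $O(\sqrt\delta)$ in norm when $\|G'\|\leq3$. So the lower bound on $a$ can be dropped. In case (ii) we may also let $\e\to0$. Then $\chi(0)\to1-q$, because $1-q$ is a root at which the right side of the equation has slope $\beta^2\av{a^2}<1$. This proves (ii).

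For (i) let $\ell(\lambda):=\log\max(|\lambda|,\e)$. Interlacing of singular values gives $|\det H|\leq\e^{-2}\|H\|^2e^{\Tr\ell(M)}$, and $\|H\|\leq C(1+\|G'\|+\|x\|_\infty)$. The function $\Tr\ell(M)$ is $C/\e$-Lipschitz. Since $\ell(\lambda)\leq\log(\lambda+2\e)$ for $\lambda\geq-\e$, \eqref{eq:logdet} bounds its mean by $N(\Upsilon+2\e+o(1))$. Now use H\"older's inequality and let $\e\to0$.
\end{proof}

\section{The Bray-Moore variational problem}\label{sec:var}

In view of \eqref{eq:KR}, for a law $\mu$ on $\R$ with finite second moment and differential entropy $\mathsf h(\mu)$ we set
\begin{equation}\label{eq:S}
S(\mu):=\mathsf h(\mu)-\frac12\log(2\pi t)-\frac{\av{\omega^2}}{2t}-\frac{(\Delta+u)^2}{2\beta^2}+\Upsilon,\qquad\Sigma:=\sup_\mu S(\mu).
\end{equation}
If $\Delta$ is regarded as a free parameter, also inside $\omega$, the right side is concave in $\Delta$ and is maximal at the value \eqref{eq:par}.

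\begin{lemma}\label{lem:S}
We have $\Sigma>0$, and $S(\mu)\leq0$ whenever $\Delta\leq0$. There are $q_0,K>0$ such that $S<0$ outside the weakly compact set $\cK:=\{\mu:q\geq q_0,\ \av{x^2}\leq K\}$. The set $\cM$ of maximisers of $S$ is nonempty and compact.
\end{lemma}

\begin{proof}
If $\Delta\leq0$, take $B=-\Delta$ in \eqref{eq:Ups}. The map $x\mapsto\omega$ is increasing with derivative $1+Ba$. So $S(\mu)$ is at most minus the relative entropy of the law of $\omega$ with respect to $N(0,t)$.

To see that $\Sigma>0$, fix $d\geq0$ and $t>0$. Let $w\sim N(0,t)$, and let $x$ be the solution of $x-d\tanh x=w$ that has the sign of $w$. On this branch $da<1$. The ratio $w/m=\atanh(m)/m-d$ increases with $|w|$. Hence $\av{m^2}/t$ decreases strictly in $t$, from a value at least $1$ down to $0$, and a unique $t$, continuous in $d$, satisfies $t=\beta^2\av{m^2}$. At $d=0$ the Gaussian Poincar\'e inequality gives $q<t\av{a^2}$, that is $\beta^2\av{a^2}>1$. For $d\geq\beta$ we have $\beta^2\av{a^2}<1$. So $\beta^2\av{a^2}=1$ for some $d>0$. For the corresponding law, using $d$ in place of $\Delta$,
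\[
S(\mu)\geq\av{-\log(1-da)-da}-\frac{d^2}{2\beta^2}>\frac{d^2}2\Big(\av{a^2}-\frac1{\beta^2}\Big)=0.
\]

Next put $\kappa:=\av{mx}/q=2\Delta+u\geq1$. We have $\av{\omega^2}\geq q(\Delta+u)^2$ and $\av{\log(1/a)}\leq2q\kappa$. Taking $B=\beta^2-1$ in \eqref{eq:Ups}, we get for $q\leq q_0$ small
\begin{equation}\label{eq:smallq}
\av{\log\tfrac1a}-\frac{\av{\omega^2}}{2t}-\frac{(\Delta+u)^2}{2\beta^2}+\Upsilon
\leq2q\kappa-\frac{(\kappa+u)^2}{4\beta^2}+2\log\beta+\frac{(1-t)^2}{2\beta^2}\leq\log\beta-\frac12-c\kappa^2,
\end{equation}
because $\log\beta<(\beta^2-\beta^{-2})/4$. As $\mathsf h(\mu)\leq\frac12\log(2\pi eq)+\av{\log(1/a)}$, it follows that $S<0$ for $q\leq q_0$. Further,
\begin{equation}\label{eq:coerc}
\av{\omega^2}+q(\Delta+u)^2\geq\av{y^2}/2\geq\av{x^2}/2,\qquad\Upsilon\leq\beta^2/2,
\end{equation}
so $S<0$ if $q\geq q_0$ and $\av{x^2}$ is large. Finally, on $\cK$ the averages of continuous functions of at most linear growth are continuous. Writing $\mathsf h$ in terms of the relative entropy with respect to $N(0,\beta^2)$ and using $t\leq\beta^2$, we see that $S$ is upper semicontinuous on $\cK$.
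\end{proof}

\begin{proposition}\label{prop:max}
Let $\mu\in\cM$ and $f:=a\eta-\Delta m$. Then $\Delta>0$, $\Lambda>0$, $\beta^2\av{a^2}<1$, and
\begin{equation}\label{eq:ids}
\av{mf}=0,\qquad\av{xf}=q(\Lambda-2t\Delta),\qquad\av{f^2}=q\Lambda(1-\beta^2\av{a^2})>0,\qquad\av{\omega^2}=t+q\Delta^2+\av{xf}.
\end{equation}
Moreover $\Sigma$ is the number $\Sigma(\beta)$ of Theorem \ref{thm:exp}.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:S}, $\Delta>0$. Let $B$ be the minimiser in \eqref{eq:Ups} and $D:=\Delta+B$. Since $\Delta$ and $B$ are unique optimisers, they can be held fixed when differentiating. So the first variation of $S-\mathsf h$ at $\mu$ is, up to a constant, the function
\begin{equation}\label{eq:EL}
\psi=\log(1+Ba)+\lambda m^2-\frac{\omega^2}{2t},\qquad\text{where}\quad\lambda:=D+\frac{\av{\omega^2}-t}{2tq}.
\end{equation}
Let $\tilde\mu$ have density proportional to $e^\psi$. By convexity of the relative entropy, $S((1-\e)\mu+\e\tilde\mu)\geq S(\mu)+\e\,{\rm KL}(\mu|\tilde\mu)+o(\e)$. Hence $\mu=\tilde\mu$.

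\emph{Step 1: identities.} Introduce
\[
X:=x+Bm,\qquad r:=\frac1{1+Ba},\qquad b:=\frac{dm}{dX}=ar,\qquad L:=2\lambda t-D^2,\qquad e:=b(DX+Lm).
\]
Then $\omega=X-Dm$, and $X$ has density proportional to $\exp(\lambda m^2-\omega^2/2t)$. With a prime denoting $d/dX$, integration by parts gives
\begin{equation}\label{eq:stein}
t\av{\phi'}=\av{\phi\,(\omega-e)}.
\end{equation}
In this proof we let
\[
f:=e-Dm=bm\Big[L-D\Big(\frac1a-\frac xm\Big)\Big].
\]
We know that $\av{m\omega}=q(\Delta+u)=qD+t\av b$, and by \eqref{eq:EL} that $\av{\omega^2}=t+q(L+D^2-2tD)$. Apply \eqref{eq:stein} to $\phi=m$, to $\phi=X$, and to $\phi=e$, for which $e'=-2mr^2e+Db+Lb^2$. This gives in turn
\begin{equation}\label{eq:idsB}
\av{mf}=0,\qquad\av{Xf}=q(L-2tD),\qquad\av{f^2}=L(q-t\av{b^2})-2t\av{me(1-r^2)}.
\end{equation}
The function $1/a-x/m=\sum_{k\geq1}\frac{2k}{2k+1}m^{2k}$ is nonnegative and strictly increasing in $|x|$. So $\av{mf}=0$ forces $L>0$, and $mf$ changes sign exactly once as $|x|$ grows, from positive to negative. Therefore
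\begin{equation}\label{eq:cheb}
\av{k\,mf}\geq0\quad\text{for every function $k$ that is nonincreasing in }|x|.
\end{equation}
The choice $k=-X/m$ gives $\av{Xf}\leq0$, that is $L\leq2tD$.

\emph{Step 2: $B=0$.} Suppose $B>0$. Then $\beta^2\av{ab}=1$, so $q-t\av{b^2}=tB\av{ab^2}$. Also $1-r^2=Bb(1+r)$. For $\phi:=mab$ we have $\phi'=ab^2-2m^2b^2(1+r)$, and the last identity in \eqref{eq:idsB} becomes
\begin{equation}\label{eq:contra}
\frac{\av{f^2}}{tB}=L\av{\phi'}-2D\av{b^2(1+r)mX}.
\end{equation}
Now $\omega-e=x-(2\Delta+B)m-f$. By \eqref{eq:stein}, and \eqref{eq:cheb} with $k=ab$,
\[
t\av{\phi'}\leq\av{ab\,mx}\leq\av{b^2mX},
\]
where the last step uses $mx\leq r\,mX$, which is equivalent to $a|x|\leq|m|$. Since $L\leq2tD$, the right side of \eqref{eq:contra} is negative. This is a contradiction.

\emph{Step 3.} So $B=0$, and $\av{mf}=0$ shows that $L=\Lambda$. Now \eqref{eq:idsB} is \eqref{eq:ids}, and $\av{f^2}>0$ gives $\beta^2\av{a^2}<1$. The relations $q=\av{m^2}$, $\av{m\omega}=q(\Delta+u)$ and \eqref{eq:EL} say that $(q,\Delta,\lambda)$ is a stationary point of \eqref{eq:BM}, and $S(\mu)$ is the value there. Conversely, take any stationary point with $\Delta>0$. Step 1 with $B=0$ applies to the law with density proportional to $\exp(\lambda m^2-\omega^2/2t)$, and shows that it satisfies Plefka's condition. So the stationary value is a value of $S$, and is at most $\Sigma$.
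\end{proof}

The next lemma will show that the fold near a typical solution is nondegenerate.

\begin{lemma}\label{lem:Gamma}
For $\mu\in\cM$ we have $\Gamma\geq\Lambda\av{f^2}>0$.
\end{lemma}

\begin{proof}
For small $|s|$ let $\mu_s$ be the law of $x_s:=x+s\eta$. It still satisfies Plefka's condition. Let $\Psi(s)$ be the right side of \eqref{eq:S} for $\mu_s$, with $\Delta$ replaced by $\Delta_s:=\Delta+s\Lambda$. Up to a constant,
\[
\Psi(s)=\av{\log(1+s(\Delta+\Lambda a))}-\frac12\log t_s-\frac{\av{\omega_s^2}}{2t_s}-\Delta_s(1-q_s)-\frac{\Delta_s^2}{2\beta^2},\qquad\omega_s:=x_s-\Delta_s\tanh x_s.
\]
Since $\Psi(s)\leq S(\mu_s)\leq\Psi(0)$, we have $\Psi''(0)\leq0$. With $e=a\eta=\Delta m+f$, the derivatives at $s=0$ are
\[
\dot q=2\Delta q,\qquad\ddot q=2\av{e^2}-4\av{m^2a\eta^2},\qquad\dot\omega=\Delta(\omega-f),\qquad\ddot\omega=2\Delta ma\eta^2-2\Lambda e.
\]
The total coefficient of $\ddot q$ is $\lambda=(\Delta^2+\Lambda)/2t$, and so
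\[
\Psi''(0)=-\av{(\Delta+\Lambda a)^2}+\lambda\ddot q+2\Delta^2-\frac{\av{(\dot\omega-2\Delta\omega)^2}}t-\frac{\av{\omega\ddot\omega}}t+4\Delta\Lambda q-\frac{\Lambda^2}{\beta^2}.
\]
As $\Delta\omega=\eta-(\Delta^2+\Lambda)m$, the terms containing $\av{m^2a\eta^2}$ cancel, leaving
\[
t\Psi''(0)=-2\av{ma\eta^3}-t\av{(\Delta+\Lambda a)^2}+(\Delta^2+\Lambda)\av{e^2}+2t\Delta^2-\Delta^2\av{(\omega+f)^2}+2\Lambda\av{\omega e}+4tq\Delta\Lambda-q\Lambda^2.
\]
Write $V:=\av{xf}=q(\Lambda-2t\Delta)$. By \eqref{eq:ids},
\begin{align*}
t\av{(\Delta+\Lambda a)^2}&=t\Delta^2+2qu\Delta\Lambda+q\Lambda^2-\Lambda\av{f^2},&\av{e^2}&=q\Delta^2+\av{f^2},\\
\av{(\omega+f)^2}&=t+q\Delta^2+3V+\av{f^2},&\av{\omega e}&=V+q\Delta(\Delta+u).
\end{align*}
Substituting, we obtain $t\Psi''(0)=-2\av{ma\eta^3}+6tq\Delta^3+2\Lambda\av{f^2}=-2\Gamma+2\Lambda\av{f^2}$.
\end{proof}

Let $U_\e$ be the set of $x\in\R^N$ whose empirical law lies in $\cK$ and is within bounded-Lipschitz distance $\e$ of $\cM$. For small $\e$, compactness shows that on $U_\e$ the quantities $\Delta$, $\Lambda$, $\Gamma$, $W$, $\av{am^2}$, $\av{f^2}$ and $1-\beta^2\av{a^2}$ are bounded above and below by positive constants. The first identity in \eqref{eq:ids} holds exactly, by the definition of $\Lambda$. The others hold up to errors that vanish with $\e$.

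\section{The soft mode}\label{sec:soft}

In this section $x$ is a deterministic point of $U_{\e_N}$, where $\e_N\to0$, and $G=G_m$. All estimates are uniform in $x$. We begin with a linear problem for the unconditioned matrix $G'$.

\begin{lemma}\label{lem:cavity}
Let $b,w$ be deterministic vectors with bounded entries. On $\Omega_0$ let $\delta=\delta[b]$ and $h=h[b]$ be the solution of
\begin{equation}\label{eq:lin}
\delta=Ah+b,\qquad h=(\beta G'-u)\delta.
\end{equation}
Let $\varsigma^2:=\beta^2\av{b^2}/(1-\beta^2\av{a^2})$ and $Z\sim N(0,1)$. Then w.o.p. $\|h\|_\infty\leq C\log N$ and
\[
\av{wh^k}=\av w\,\E[(\varsigma Z)^k]+o(1),\qquad k=1,2,3,4.
\]
\end{lemma}

\begin{proof}
The solution is $\delta=b+R(\beta G'-u)b$. On $\Omega_0$ both $\delta$ and $h$ have norm $O(\sqrt N)$ and are $C$-Lipschitz. So $\beta^2\av{\delta^2}=\tilde\varsigma^2+o(1)$ w.o.p. for some deterministic $\tilde\varsigma$.

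Let $\delta^{(i)}$ and $R^{(i)}$ be the corresponding objects with site $i$ removed and $u$ unchanged. Let $g_i$ be the $i$-th column of $G'$ without its diagonal entry. Off site $i$ we have $\delta=\delta^{(i)}+\beta\delta_iR^{(i)}g_i$, and hence
\[
h_i=\beta(g_i,\delta^{(i)})+\big(\beta^2(g_i,R^{(i)}g_i)+\beta G'_{ii}-u\big)\delta_i.
\]
Since $\Tr R^{(i)}=\Tr R+O(1)$, Lemma \ref{lem:bulk}(ii) and concentration of quadratic forms show that the bracket is $o(1)$ w.o.p. The first term equals $\beta\|\delta^{(i)}\|Z_i/\sqrt N$ with $Z_i$ standard Gaussian. Using $\delta_i=a_ih_i+b_i$, we get w.o.p.
\[
h_i=\tilde\varsigma Z_i+o(1)(1+|Z_i|).
\]
This bounds $\|h\|_\infty$ and identifies the mean of $\av{wh^k}$ once $h$ is truncated at $C\log N$. The truncated average has Lipschitz constant $O(N^{-1/2}\log^3N)$, so it concentrates. Finally $\av{\delta^2}=\tilde\varsigma^2\av{a^2}+\av{b^2}+o(1)$, which gives $\tilde\varsigma^2=\varsigma^2+o(1)$.
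\end{proof}

The soft mode is the solution $(\xi,\dot\sigma)$ of
\begin{equation}\label{eq:soft}
\nabla^2F(m)\,\xi=-\dot\sigma m,\qquad\av{m\xi}=\Delta q.
\end{equation}
To avoid the unbounded matrix $A^{-1}$ we write $\xi=A\zeta$ and $\dot\vartheta:=-2t\Delta-\dot\sigma$. Then \eqref{eq:soft} is the bordered system
\begin{equation}\label{eq:border}
(I+uA-\beta GA)\zeta+(\sqrt N\dot\vartheta)\frac m{\sqrt N}=0,\qquad\Big(\frac{Am}{\sqrt N},\zeta\Big)=\sqrt N\Delta q,
\end{equation}
in the unknowns $(\zeta,\sqrt N\dot\vartheta)$. Its matrix has a bounded inverse whenever $H_\perp\geq c$, $\|G\|\leq C$ and $\av{am^2}\geq c$, in particular on $\Omega_0$. Indeed, multiplying the first equation by $A^{1/2}$ and projecting on $n^\perp$ and on $n$ determines $A^{1/2}\zeta$ and $\dot\vartheta$, and the equation then determines $\zeta$.

\begin{lemma}\label{lem:soft}
W.o.p., $|\zeta_i|\leq C(|x_i|+\log N)$ for all $i$, and
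\begin{equation}\label{eq:softstats}
\dot\sigma=o(1),\qquad\av{\xi^2}=W+o(1),\qquad\av{f\xi}=\av{f^2}+o(1),\qquad N^{-1}\nabla^3F(m)[\xi,\xi,\xi]=-2\Gamma+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta:=\xi-\Delta m$, which is orthogonal to $m$. By \eqref{eq:cond}, $\beta G\xi-\Delta y-\beta G'\delta$ is a multiple of $m$. So \eqref{eq:border} says that, for some scalar $\gamma$,
\[
\zeta=\eta+\gamma m+h,\qquad h:=(\beta G'-u)\delta,\qquad\delta=Ah+f+\gamma am.
\]
Thus $\delta=\delta[f]+\gamma\,\delta[am]$. By Lemma \ref{lem:cavity}, the condition $\av{m\delta}=0$ reads $o(1)+\gamma(\av{am^2}+o(1))=0$, so $\gamma=o(1)$. Therefore the conclusions of Lemma \ref{lem:cavity} hold for $h$, and by \eqref{eq:ids} its variance is $\varsigma^2=t\Lambda+o(1)$. This gives the bound on $\zeta_i$, the value of $\av{f\xi}$, and $\av{\xi^2}=q\Delta^2+q\Lambda+o(1)$.

Take the scalar product of the first equation in \eqref{eq:border} with $m$ and use $\beta Gm=y$. We get
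\[
q\dot\sigma=\av{m\zeta}-\av{x\xi}-2tq\Delta=q\Lambda-\av{xf}-2tq\Delta+o(1)=o(1),
\]
by \eqref{eq:ids}. Finally,
\begin{equation}\label{eq:third}
N^{-1}\nabla^3F(m)[\xi,\xi,\xi]=-2\av{ma\zeta^3}+6\beta^2\av{m\xi}\av{\xi^2}.
\end{equation}
Here $\av{ma\zeta^3}=\av{ma\eta^3}+3t\Lambda\av{ma\eta}+o(1)$ and $\av{ma\eta}=\Delta q$. So \eqref{eq:third} equals $-2\av{ma\eta^3}+6tq\Delta^3+o(1)$.
\end{proof}

We call $(m,G)$ \emph{good}, and write $(m,G)\in\cG$, if $x\in U_{\e_N}$, $H_\perp\geq c_0$, $\|G\|\leq C$, and the conclusions of Lemma \ref{lem:soft} hold. The constants and the sequence $o(1)$ are fixed so that $(m,G_m)$ is good w.o.p.

We record what $\dot\sigma$ says about the spectrum. If $H_\perp\geq c_0$ then $\nabla^2F\leq-c_0$ on $m^\perp$, so $\lambda_2\leq-c_0$. Also $\|\nabla^2F\,\xi\|\leq|\dot\sigma|\,\|\xi\|/\Delta$. Hence, for small $\dot\sigma$, the vector $\xi$ makes an angle $O(\dot\sigma)$ with the top eigenvector. Testing \eqref{eq:soft} against this eigenvector gives
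\begin{equation}\label{eq:lambda}
\lambda_1=-\dot\sigma\,\frac{\Delta q}{\av{\xi^2}}\,(1+O(\dot\sigma)).
\end{equation}

\begin{proposition}\label{prop:det}
We have
\begin{equation}\label{eq:det}
\E|\det H|=e^{N\Upsilon+o(N)},\qquad\big(\E|\det H|^4\big)^{1/4}\leq C\sqrt N\,\E|\det H|,
\end{equation}
and for every fixed $r\geq0$
\begin{equation}\label{eq:tilt}
\E\Big[|\det H|\,e^{-\frac r2\Tr G_m-\frac{r^2}4}\Big]=\big(e^{-r\Delta/\beta}+o(1)\big)\,\E|\det H|.
\end{equation}
\end{proposition}

\begin{proof}
On $\Omega_0$ write $\det H=\Pi\det H_\perp$, where the Schur complement $\Pi$ is bounded. The function $\log\det H_\perp$ is $C$-Lipschitz on $\Omega_0$. Let $\mathcal L$ be the mean of its extension. Since $\det H_\perp=(n,M^{-1}n)\det M$, Lemma \ref{lem:bulk}(ii) gives $\mathcal L=N\Upsilon+o(N)$. Use concentration on $\Omega_0$, and Lemma \ref{lem:bulk}(i) with the Cauchy-Schwarz inequality off $\Omega_0$. This yields $\E|\det H|^4\leq Ce^{4\mathcal L}$.

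For the lower bound, let $z\in n+n^\perp$ be the vector with $Hz=\Pi n$. By \eqref{eq:soft},
\[
A^{1/2}z=\frac{\|A^{1/2}m\|}{N\Delta q}\,\xi,\qquad\Pi=\frac{\av{am^2}}{\Delta q}\,\dot\sigma.
\]
Let $w:=f/\|f\|$, a deterministic unit vector orthogonal to $m$, and decompose $G'=G''+\tau ww^T$. Here $\tau\sim N(0,2/N)$ is independent of $G''$. The determinant of $H$ is an affine function of $\tau$. On $\Omega_0$ the adjugate of $H$ is $\det H_\perp\,(zz^T+\Pi H_\perp^{-1})$. So w.o.p. the slope of this affine function has absolute value at least
\[
\beta\det H_\perp\,\big[(w,A^{1/2}z)^2-C|\Pi|\big]\geq c\det H_\perp,
\]
by \eqref{eq:softstats}. The slope does not depend on $\tau$, and $\E|\alpha+\alpha'\tau|\geq|\alpha'|\,\E|\tau|$ for all constants $\alpha,\alpha'$. Thus $\E|\det H|\geq cN^{-1/2}e^{\mathcal L}$, which proves \eqref{eq:det}.

By \eqref{eq:cond}, $\Tr G_m=\Tr(PG')+2(\Delta+u)/\beta$. Let $\tilde H$ be $H$ with $G'$ replaced by $G'-rP/N$. By the Cameron-Martin formula, the left side of \eqref{eq:tilt} equals
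\[
(1+o(1))\,e^{-r(\Delta+u)/\beta}\,\E|\det\tilde H|,
\]
and also $\E|\det\tilde H|^2\leq Ce^{2\mathcal L}$. Now $\tilde H=H+\beta rN^{-1}A^{1/2}PA^{1/2}$. On $\Omega_0$ this changes $\Pi$ by $O(1/N)$. It multiplies $\det H_\perp$ by $\exp(\beta rN^{-1}\Tr R+o(1))$, which w.o.p. is $e^{ru/\beta}+o(1)$. Hence
\[
\E|\det\tilde H|=(e^{ru/\beta}+o(1))\,\E|\det H|+O(e^{\mathcal L}/N).
\]
The last term is negligible, by the lower bound just proved.
\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{sec:exp}

\begin{lemma}\label{lem:LD}
Let $I(V):=\int_V\rho(x)\,(\E|\det H|^2)^{1/2}\,dx$. Then $I(\R^N)\leq e^{N\Sigma+o(N)}$, and for every $\e>0$ there is $c>0$ such that $I(\R^N\setminus U_\e)\leq e^{N(\Sigma-c)}$ for $N$ large.
\end{lemma}

\begin{proof}
For $\|m\|\leq1/2$ we have $\nabla^2F(m)\,m=x-m/a+2tm=O(\|m\|^3)$, so $(\E|\det H|^2)^{1/2}\leq C^N\|m\|^2$. In polar coordinates, $(2\pi t)^{-N/2}dm$ integrates over the sphere to $(e/\beta^2)^{N/2}\,d\|m\|/\|m\|$, up to a factor polynomial in $N$. Hence the region $\|m\|\leq e^{-C'N}$ contributes at most $1$ if $C'$ is large.

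On the rest of $\{q\leq q_0\}$ we use Lemma \ref{lem:bulk}(i), \eqref{eq:smallq} and $\|x\|_\infty\leq1+Nq\kappa$. In the same coordinates, this region contributes $o(1)$. By \eqref{eq:coerc}, so does $\{q\geq q_0,\ \av{x^2}>K\}$, after enlarging $K$ if necessary.

On $\cK$ the factor $(1+\|x\|_\infty)^2$ is polynomial in $N$. Apply Sanov's theorem with reference measure $N(0,\beta^2)$, and the upper bound in Varadhan's lemma \cite{DZ}. The contribution of a closed subset of $\cK$ is then at most $\exp(N\sup S+o(N))$, with the supremum taken over that subset. The claims follow from Lemma \ref{lem:S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Lemma \ref{lem:LD} gives $\E\cN\leq e^{N\Sigma+o(N)}$. For the lower bound, fix $\mu\in\cM$ and restrict \eqref{eq:KR} to the set of typical samples from $\mu^{\otimes N}$. This set has Lebesgue measure $e^{N\mathsf h(\mu)+o(N)}$, and lies in $U_{\e_N}$ if $\e_N\to0$ slowly enough. By \eqref{eq:det}, $\E\cN\geq e^{NS(\mu)-o(N)}$. Proposition \ref{prop:max} identifies $\Sigma$ with $\Sigma(\beta)$.

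Fix $\e>0$. By \eqref{eq:border}, $\dot\sigma$ is $CN^{-1/2}$-Lipschitz on $\Omega_0$. By Lemma \ref{lem:soft}, its median is as small as we like on $U_{\e'}$, for $\e'$ small and $N$ large. So for $x\in U_{\e'}$, Lemma \ref{lem:bulk}(ii) and \eqref{eq:lambda} show that the event in \eqref{eq:exp} fails for $G_m$ with probability at most $e^{-c''N}$, for some $c''>0$. By \eqref{eq:KR} and the Cauchy-Schwarz inequality, the expected number of solutions for which it fails is at most $e^{-c''N/2}I(\R^N)+I(\R^N\setminus U_{\e'})$. Lemma \ref{lem:LD} concludes the proof.
\end{proof}

\section{Folds and the proof of Theorem \ref{thm:main}}\label{sec:pairs}

From now on $\e_N\to0$ so slowly that $I(\R^N\setminus U_{\e_N})=o(\E\cN)$. For $r\geq0$ put $\Theta_r:=e^{-\frac r2\Tr G-\frac{r^2}4}$, the density of the law of $G-rN^{-1}I$ with respect to that of $G$. Since $\Tr G_m\geq\Tr(PG')$, we have $\E[\Theta_r(G_m)^4]\leq C$ for all $m$. Then \eqref{eq:KR}, H\"older's inequality, Lemma \ref{lem:soft} and Proposition \ref{prop:det} give, for every bounded Lipschitz function $\psi$,
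\begin{equation}\label{eq:Qfacts}
\Q_N[\Theta_r\mathbf 1_{\cG^c}]\to0,\qquad\Q_N[\psi(\Delta)\Theta_r]-\Q_N[\psi(\Delta)e^{-r\Delta/\beta}]\to0.
\end{equation}
In particular $\Q_N(\cG)\to1$.

The equation $\nabla F(m)+\sigma m=0$ is the TAP equation for the matrix $G+(\sigma/\beta)I$. We follow its solutions from a good one, using $Q$ as the parameter. Let $s_N:=N^{-1/2}\log N$.

\begin{lemma}\label{lem:arc}
Let $m\in\Crit(G)$ be good. There is a smooth, locally unique arc $(m_s,\sigma_s)$, $|s|\leq s_N$, through $(m,0)$, with
\[
\nabla F(m_s)+\sigma_sm_s=0,\qquad Q(m_s)=q(1+2\Delta s).
\]
Its derivative at $s=0$ is $(\xi,\dot\sigma)$. Uniformly along the arc,
\begin{equation}\label{eq:arc}
\ddot\sigma_s=\frac{2\Gamma}{\Delta q}+o(1),\qquad\|\dot m_s-\xi\|=o(\sqrt N),\qquad\Delta(m_s)=\Delta+o(1).
\end{equation}
The matrix $\nabla^2F(m_s)+\sigma_s I$ is negative definite if $\dot\sigma_s>0$, and nondegenerate of index one if $\dot\sigma_s<0$.
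\end{lemma}

\begin{proof}
Put $\vartheta_s:=\beta^2(1-Q(m_s))-\sigma_s$ and $x_s:=\atanh m_s$. The equation is $\beta Gm_s-x_s-\vartheta_sm_s=0$. Its derivative, together with that of the constraint, is \eqref{eq:border} for $\zeta_s:=\dot x_s$, with $(m,A,u)$ replaced by $(m_s,A_s,\vartheta_s)$ on the left sides. By the implicit function theorem the arc exists as long as this system is invertible.

Let $\ell:=\log N$ and suppose that $\|\zeta_s-\zeta\|+\sqrt N|\dot\vartheta_s-\dot\vartheta|\leq\ell^3$ up to some time in the window. Then
\[
\|x_s-x\|\leq C\ell,\qquad|x_{s,i}-x_i|\leq Cs_N(|x_i|+\ell^3),\qquad|\vartheta_s-u|\leq Cs_N.
\]
Since $a$ and its derivative decay exponentially in $|x|$, and $|\zeta_i|\leq C(|x_i|+\ell)$, it follows that
\[
\|A_s-A\|\leq C\ell^4N^{-1/2},\qquad\|(A_s-A)\zeta\|\leq C\ell\,\|x_s-x\|\leq C\ell^2.
\]
So the system keeps a bounded inverse, and its solution at time $0$ solves it at time $s$ up to an error of norm $C\ell^2$. Hence $\|\zeta_s-\zeta\|+\sqrt N|\dot\vartheta_s-\dot\vartheta|\leq C\ell^2$. This improves the assumption, which therefore holds on the whole window. It follows that $\dot\sigma_s$, $\av{\dot m_s^2}$, $\Delta(m_s)$ and the right side of \eqref{eq:third} change by $o(1)$ along the arc.

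Differentiate the equation twice and take the scalar product with $\dot m_s$. Using $(\nabla^2F+\sigma_s)\dot m_s=-\dot\sigma_sm_s$ and $(m_s,\ddot m_s)=-\|\dot m_s\|^2$, we get
\[
N\Delta q\,\ddot\sigma_s=-\nabla^3F(m_s)[\dot m_s,\dot m_s,\dot m_s]-3\dot\sigma_s\|\dot m_s\|^2.
\]
With \eqref{eq:softstats} this gives \eqref{eq:arc}. Finally, $\nabla^2F(m_s)+\sigma_sI$ stays negative definite on $m_s^\perp$. The vector $\dot m_s$ is orthogonal to $m_s^\perp$ for this quadratic form, and the value of the form on it is $-N\Delta q\,\dot\sigma_s$.
\end{proof}

Define the \emph{age} of a good solution by
\[
\sA:=-\frac N\beta\min_{|s|\leq s_N}\sigma_s,
\]
and put $\sA:=0$ for the other solutions. It measures for how long the solution survives as $r$ increases in $G-rN^{-1}I$.

\begin{proposition}\label{prop:age}
Under $\Q_N$, $\Delta\sA/\beta$ converges in distribution to a standard exponential random variable.
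\end{proposition}

\begin{proof}
Fix $r>0$, put $\tilde G:=G-rN^{-1}I$, and let $\psi\geq0$ be bounded and Lipschitz. Almost surely all nonzero solutions for $G$ and for $\tilde G$ are nondegenerate.

Let $m\in\Crit(G)$ be good with $\sA>r$. Follow its arc in the direction of decreasing $\sigma$ until $\sigma=-\beta r/N$. By strict convexity $\dot\sigma_s$ does not vanish on the way, and we arrive at a point of $\Crit(\tilde G)$. This map is injective, because continuation in $\sigma$ along nondegenerate solutions is unique. It changes $\Delta$ by $o(1)$. Taking expectations and dividing by $\E\cN$,
\[
\Q_N[\psi(\Delta)\mathbf 1_{\sA>r}]\leq\Q_N[\psi(\Delta)\Theta_r]+o(1).
\]

Conversely, let $\tilde m\in\Crit(\tilde G)$ be good for $\tilde G$. Follow its arc in the direction of increasing $\sigma$. By \eqref{eq:arc}, $\sigma$ reaches $\beta r/N$ at some $|s|\leq CN^{-1/2}$. This defines an injection into $\Crit(G)$. If the image is good, its arc passes through $\tilde m$ with $\dot\sigma\neq0$ there, so its age exceeds $r$. Therefore
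\[
\Q_N[\psi(\Delta)\Theta_r\mathbf 1_\cG]\leq\Q_N[\psi(\Delta)\mathbf 1_{\sA>r}]+\|\psi\|_\infty\Q_N(\cG^c)+o(1).
\]
Together with \eqref{eq:Qfacts}, the two inequalities give
\[
\Q_N[\psi(\Delta)\mathbf 1_{\sA>r}]-\Q_N[\psi(\Delta)e^{-r\Delta/\beta}]\to0.
\]
On $\cG$ the variable $\Delta$ stays in a compact subset of $(0,\infty)$. So $(\Delta,\sA)$ is tight, and in every subsequential limit the conditional law of $\sA$ given $\Delta$ is exponential with rate $\Delta/\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a good solution, \eqref{eq:arc} gives
\begin{equation}\label{eq:parabola}
\sigma_s=\dot\sigma s+(1+o(1))\frac{\Gamma}{\Delta q}s^2,\qquad|s|\leq s_N.
\end{equation}
If the minimum of $\sigma_s$ is at an end of the window, then $\sA\geq c\log^2N$. By Proposition \ref{prop:age} this has vanishing probability. Otherwise
\[
\sE_N:=\frac{\Delta\sA}{\beta}=(1+o(1))\frac{N(\Delta q\,\dot\sigma)^2}{4t\Gamma}.
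\]
As $\sE_N$ is tight, with probability tending to one $\sigma_s$ has a second zero $s_*$ with $|s_*|\leq s_N/2$. Call such good solutions \emph{regular}, and put $T(m):=m_{s_*}\in\Crit(G)$. By \eqref{eq:parabola},
\begin{equation}\label{eq:sstar}
s_*=-(1+o(1))\frac{\Delta q\,\dot\sigma}{\Gamma},\qquad|s_*|=(2+o(1))\sqrt{\frac{t\,\sE_N}{N\Gamma}}.
\end{equation}
The derivative of $\sigma_s$ has opposite signs at $0$ and $s_*$. By Lemma \ref{lem:arc}, one of $m$ and $T(m)$ is a nondegenerate local maximum and the other has index one.

Two arcs through the same point $(m',0)$ are graphs over intervals of values of $Q$, and they agree on the intersection of these intervals. On their union $\sigma$ is strictly convex in $Q$, so it has at most two zeros. Hence $T$ is injective, and $T(T(m))=m$ whenever $T(m)$ is also regular. We match $m$ with $m':=T(m)$ when both are regular. By injectivity, the number of unmatched regular solutions is at most the number of solutions that are not regular. So $m$ is matched with $\Q_N$-probability tending to one. This also proves the claims on $\cN_0$ and $\cN_1$.

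It remains to compute the three quantities in \eqref{eq:main}. By \eqref{eq:softstats}, \eqref{eq:arc} and \eqref{eq:lambda},
\[
\|m-m'\|=(1+o(1))\,|s_*|\sqrt{NW},\qquad|\lambda_1|=(1+o(1))\frac{\Gamma|s_*|}{W}.
\]
Along the arc, $\frac d{ds}F(m_s)=-\sigma_s(m_s,\dot m_s)=-N\Delta q\,\sigma_s$. Integrating \eqref{eq:parabola} from $0$ to $s_*$ gives
\[
|F(m)-F(m')|=(1+o(1))\frac{N\Gamma|s_*|^3}{6}.
\]
Inserting \eqref{eq:sstar}, the vector in \eqref{eq:main} equals $(1+o(1))(\sE_N^{1/2},\sE_N^{1/2},\sE_N^{3/2})$, and Proposition \ref{prop:age} concludes the proof. The same integral shows that, beyond the saddle, $F(m_s)$ exceeds its value at the local maximum before the end of the window. This is the escape path mentioned in Section 1.
\end{proof}

\end{document}
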